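# Approximation schemes for longest increasing and common subsequences in almost optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the longest increasing subsequence (LIS) of an array of size $n$ has length at least $\lambda n$. For every constant $\varepsilon>0$, we give a randomized algorithm that estimates this length within a factor $1+\varepsilon$ in time $n^{o(1)}/\lambda$. Since $\Omega(1/\lambda)$ queries are necessary, this is optimal up to the factor $n^{o(1)}$. It answers the open question of Andoni, Nosatzki, Sinha and Stein, who obtained the approximation factor $\lambda^{-o(1)}$ in this time. As a consequence, the length of the longest common subsequence of two strings of length $n$, over any alphabet, can be estimated within a factor $1+\varepsilon$ in time $n^{1+o(1)}$. The best factor previously known in almost linear time was $\exp(\log n/(\log\log n)^{c})$.

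## 1. Introduction

Let $f:[n]\to\mathbb R$ be an array. An *increasing subsequence* is a set of indices $i_1<\dots<i_m$ with $f(i_1)\le\dots\le f(i_m)$, and $\mathrm{lis}_f$ denotes the largest size of such a set. It can be computed in $O(n\log n)$ time [Fre75]. We ask how well it can be estimated from a small part of the array.

Saks and Seshadhri [SS17] obtained additive error $\delta n$ in time $(1/\delta)^{O(1/\delta)}(\log n)^{O(1)}$. If $\mathrm{lis}_f\ge\lambda n$, this gives a $(1+\varepsilon)$-approximation, but the time is sublinear only for $\lambda=\Omega(\log\log n/\log n)$. Later algorithms reached smaller $\lambda$ by giving up accuracy. Rubinstein, Seddighin, Song and Sun [RSSS19] obtained the factor $O(\lambda^{-3})$ in time $\tilde O(\sqrt n/\lambda^7)$, and other tradeoffs followed [MS21, NV21]. Andoni, Nosatzki, Sinha and Stein [ANSS22] obtained the factor $\lambda^{-o(1)}$ in time $n^{o(1)}/\lambda$. They noted the lower bound $\Omega(1/\lambda)$ and asked whether the factor $1+\varepsilon$ is possible in time $n^{o(1)}/\lambda$. We show that it is.

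**Theorem 1.1.** *Fix $\varepsilon,\delta>0$. There is a randomized algorithm that, given an array $f$ of size $n$ and $\lambda\in(0,1]$, runs in time $O(n^\delta/\lambda)$ and outputs a number $\mathrm{est}$ such that, with probability at least $3/4$,*
$$(1-\varepsilon)\,\mathrm{lis}_f-\lambda n\le\mathrm{est}\le\mathrm{lis}_f .$$
*Its queries are nonadaptive, and it uses the values of $f$ only through comparisons.*

When $\mathrm{lis}_f\ge\lambda n$, running the algorithm with $\varepsilon\lambda$ in place of $\lambda$ gives a multiplicative estimate. Theorem 1.1 also yields an approximation scheme for the longest common subsequence (LCS).

**Theorem 1.2.** *Fix $\varepsilon,\delta>0$. There is a randomized algorithm that, given two strings $x,y$ of length at most $n$ over an ordered alphabet of any size, runs in time $O(n^{1+\delta})$ and, with probability at least $3/4$, outputs a number between $(1-\varepsilon)\,\mathrm{lcs}(x,y)$ and $\mathrm{lcs}(x,y)$.*

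The hidden constants are computable from $\varepsilon$ and $\delta$. Letting $\delta$ tend to zero slowly therefore gives the running times $n^{o(1)}/\lambda$ and $n^{1+o(1)}$. The constants are very large, and we have not tried to reduce them. Both algorithms estimate the length without producing a subsequence. Medians of independent runs reduce the failure probability as usual.

### 1.1 Related work and neighboring problems

For constant $\lambda$, the algorithm of [SS17] remains faster than ours. That algorithm is adaptive. Nonadaptive algorithms need $(\log n)^{\Omega(\log(1/\delta))}$ queries for additive error $\delta n$ [NV21].

Exact LCS has no strongly subquadratic algorithm under the Strong Exponential Time Hypothesis [ABV15, BK15]. In linear time, the approximation factor $\sqrt n$ was improved to $n^{0.498}$ [HSSS19], to $n^{0.4}$ [BCD21], and to $\exp(\log n/(\log\log n)^c)$ by Nosatzki [Nos21]. Nosatzki also pointed out that a positive answer to the question of [ANSS22] would give Theorem 1.2, and we use that reduction. Mao and Rubinstein [MR26] gave approximation schemes for LCS and edit distance in time $n^2/2^{(\log n)^{\Omega(1)}}$. A recent preprint of OpenAI [OAI26] gives an almost linear approximation scheme for edit distance. Such an estimate gives no multiplicative information about an LCS of length $o(n)$.

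We build on several earlier ideas.

- Our chain testing problem extends the Genuine-LIS problem of [ANSS22] to partial orders.
- Giving subproblems different precisions goes back to [AKO10].
- Tables on a tree are refined in rounds in [OAI26], using an entropy-regularized prediction from earlier rounds and a sample of the current round. Our testers share this outline. The analysis in [OAI26] confines an alignment to a narrow band, a property that we do not have.
- Our predictor uses multiplicative updates and entropic projections, as in [Lit88, Cov91, KWK10].
- Representing a set by its first element in a random order is due to Cohen [Coh97].

The main new ingredients are the hub lemma (§5.3) and the use of a coarse tester at many scales inside an accurate one (§5.5 and §7).

### 1.2 Obstacles to multiplicative estimation

Placing arrays side by side with increasing value ranges adds their LIS lengths. Placing them with decreasing value ranges takes the maximum. An array with a short LIS can therefore encode a formula of sums and maxima of depth $\Theta(\log n)$. Sampling the terms of a sum creates noise, and every maximum above that sum turns noise into bias.

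One can try to cut a subproblem into $K$ pieces and evaluate only a few of them. However, there are exponentially many ways to cut it. Some poor way may look excellent on the sampled pieces, so we must commit to a short list of choices before seeing the sample. In a sparse instance, an optimal subsequence can be irregular at every scale, and geometry does not supply such a list.

## 2. The ideas behind the algorithm

**Testing a chain.** We first study an abstract problem. A partial order is known, but only some of its elements are *genuine*. We must estimate the longest genuine chain while inspecting few elements. Polynomial running time is acceptable here, because we will only apply the tester to orders of size $n^{O(\delta)}$.

**Rounds and predictions.** We cut chains recursively into $K$ pieces, where $K$ is polylogarithmic in the size $N$ of the order. Each subproblem receives a sequence of estimates, one per round. In round $j$ it reads the earlier estimates of all its children and predicts a distribution over ways of cutting. It then evaluates that distribution on a sample of the children's round-$j$ estimates. Each round multiplies the number of inspections by about $K$. We can thus afford a number of rounds equal to a small constant times the depth $\log N/\log K$.

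**Cutting with few bits.** The cost of learning where to cut is governed by the description length of the cut points. We show that a chain can be rerouted slightly so that this length, summed along a typical branch of the recursion, is only $O(\log N)$. This already gives a *basic tester* with a polylogarithmic approximation factor.

**Boosting the accuracy.** The *improved tester* predicts the increase of the estimates from one round to the next. A wrong prediction then loses nothing permanently. It only delays information by one round. There are $O(\log N)$ mistakes along a branch, which is still too many by a factor of order $\log\log N$.

**Closing the gap.** We also run the basic tester on the increases across blocks of $L$ levels. It passes a fraction $L^{-O(1)}$ of the information through the block without delay. We show that each block length in a rapidly growing sequence reduces the effect of the mistakes by a constant factor. There are enough block lengths to remove the factor $\log\log N$.

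## 3. Preliminaries

### 3.1 Basic definitions

Index intervals consist of positive integers. An interval is *dyadic* if it has the form $(i2^s,(i+1)2^s]$. We write $\mathrm{node}(I)$ for the smallest dyadic interval containing $I$. The center of $\mathrm{node}(I)$ lies between $\min I$ and $\max I$. In particular, disjoint intervals have different nodes.

We write $\langle x,w\rangle=\sum_e x(e)w(e)$ and $\mathrm{KL}(x\|w)=\sum_e x(e)\ln(x(e)/w(e))$. The vector $w$ need not sum to one.

The parameters $\varepsilon,\delta,\kappa\in(0,1)$ are constants, and $n$ and $N$ are assumed large in terms of them. An exponent written as $O(1)$ in a running time is an absolute constant. Other hidden constants may depend on the parameters.

### 3.2 The chain testing problem

A *labeled poset* is a finite partial order $P$ in which each element $z$ has a nonempty index interval $I(z)$, its *label*. We require that $z\prec z'$ implies $\max I(z)<\min I(z')$. The order and the labels are given explicitly.

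Some elements are *genuine*. An algorithm learns whether an element is genuine by *inspecting* it. Let $\mathrm{ht}(P)$ be the largest size of a chain of genuine elements.

For a size bound $N$ and a constant $\kappa$, we use the following parameters.

| Name | Symbol | Value |
|---|---|---|
| Logarithmic size | $k$ | $\lceil\ln N\rceil$ |
| Branching | $K$ | $\lceil k^{100/\kappa}\rceil$ |
| Depth bound | $D$ | $k/\ln K$ |
| Number of rounds | $R$ | $\lfloor\kappa D/4\rfloor$ |
| Sampling rate | $p$ | $k^{10}/K$ |
| Precision | $\eta$ | $k^{-3}$ |

Note that $K^R\le 2N^{\kappa/4}$, and that $K^d\le N$ implies $d\le D$.

## 4. The main theorems

Both testers have a random *seed* that restricts which labels they inspect. The restriction does not depend on the poset, so many runs can share it.

**Theorem 4.1 (Basic tester).** *For every $\kappa$ there is a constant $c$ such that, for all large $N$ and all $m\ge1$, an algorithm **BasicTest** has the following properties.*

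- *Its seed defines a relation "$\omega$ sees $\omega'$" on dyadic intervals $\omega'\subseteq\omega$, and*
$$\Pr[\omega\text{ sees }\omega']\le\frac1m\Big(\frac{N|\omega|}{|\omega'|}\Big)^{\kappa}.$$
*The relation within $\omega$ can be computed in time $(N|\omega|)^{O(1)}$.*
- *On a labeled poset $P$ with fewer than $N$ elements and all labels inside $\omega$, it runs in time $N^{O(1)}$. It inspects $z$ only if $\omega$ sees $\mathrm{node}(I(z))$.*
- *With probability at least $3/4$, it accepts if $\mathrm{ht}(P)\ge m$ and rejects if $\mathrm{ht}(P)<m/(\ln N)^c$.*

**Theorem 4.2 (Improved tester).** *Fix $\varepsilon$ and $\kappa$. Let $N$ be large and let $T=K^d\le N$, where $d\ge1$. An algorithm **ImprovedTest** has the following properties.*

- *Its seed defines a set $S\subseteq[N]$, computable in time $N^{O(1)}$, with $\Pr[i\in S]\le N^\kappa/T$ for every $i$.*
- *On a labeled poset $P$ with fewer than $N$ elements, each labeled by a single integer in $[N]$, it runs in time $N^{O(1)}$. It inspects only elements with labels in $S$.*
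- *With probability at least $3/4$, it accepts if $\mathrm{ht}(P)\ge(1+\varepsilon)T$ and rejects if $\mathrm{ht}(P)<(1-\varepsilon)T$.*

We prove these in §6 and §7, and deduce Theorem 1.1 in §8. Theorem 1.2 then follows by the reduction of [HS77, Nos21].

*Proof of Theorem 1.2.* List the pairs $(i,j)$ with $x_i=y_j$ by increasing $i$, and for equal $i$ by decreasing $j$. Give the pair $(i,j)$ the value $(n+1)j-i$. The LIS of this array has length $\mathrm{lcs}(x,y)$. After sorting the symbols, any entry can be found in $O(\log n)$ time.

If the symbol $s$ occurs $a_s$ times in $x$ and $b_s$ times in $y$, the size of the array is
$$M=\sum_s a_sb_s\le\sum_s\min(a_s,b_s)(a_s+b_s)\le 2n\cdot\mathrm{lcs}(x,y).$$
Apply Theorem 1.1 with $\varepsilon/2$, $\delta/2$ and $\lambda=\varepsilon/(4n)$. Then $\lambda M\le\varepsilon\,\mathrm{lcs}(x,y)/2$. Since $M\le n^2$, the time is $O(n^{1+\delta})$. ∎

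## 5. Building blocks for the testers

### 5.1 Random bits and sampled sums

Each tester defines a table, level by level. The analysis regards all random bits as drawn in advance and all entries as defined. The algorithm evaluates only the entries it needs, and stores them. The bits used at level $h$ are independent of all lower levels, so we may condition on the lower levels when analyzing level $h$.

For every level $h$ and dyadic interval $\omega$ there is an independent coin $(h,\omega)$ that is heads with probability $p$. The *sampled sum* of numbers $y_\omega$ at level $h$ is the sum of $y_\omega/p$ over those $\omega$ whose coin is heads.

**Proposition 5.1.** *If $0\le y_\omega\le3k/K$ and $Y=\sum_\omega y_\omega$, then the sampled sum is within $\eta(1+Y)$ of $Y$, except with probability $2e^{-k^3/8}$.*

*Proof.* The terms are independent and lie in $[0,3k^{-9}]$, and the variance is at most $3k^{-9}Y$. Apply Bernstein's inequality. ∎

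### 5.2 States, splits and flows

Adjoin to $P$ an unlabeled least element. A *state* $\sigma$ of level $h\ge0$ is a pair $(u,v)$ with $u\prec v$, together with the number $h$. We use the following notation.

- $Z(\sigma)=Z(u,v)=\{z:u\preceq z\preceq v\}$.
- $\mathrm{ht}(\sigma)$ is the largest size of a genuine chain in $Z(\sigma)\setminus\{u\}$.
- $I(\sigma)$ is $I(v)$ if $h=0$. Otherwise it is the smallest interval containing all labels in $Z(\sigma)\setminus\{u\}$. We put $\mathrm{node}(\sigma)=\mathrm{node}(I(\sigma))$.
- A state $(u,v)$ of level $0$ is *genuine* if $v$ is genuine.

For $h\ge1$, the *children* of $\sigma$ are the states $(z,z')$ of level $h-1$ with $z,z'\in Z(\sigma)$. Their nodes lie inside $\mathrm{node}(\sigma)$.

A chain $z_0\prec\dots\prec z_K$ in $Z(\sigma)$ gives a *split*, consisting of the $K$ children $(z_{i-1},z_i)$. We identify a split with the uniform distribution on these children. A *flow* is a convex combination of splits. Splits are paths in a layered graph, so the flows form a projection of a polytope with $N^{O(1)}$ constraints.

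The children in a split have disjoint labels, and their genuine chains can be concatenated. Thus every flow $x$ satisfies
$$\sum_{e:\ \mathrm{node}(e)=\omega}x(e)\le\frac1K\quad\text{for all }\omega,\qquad\qquad\langle x,\mathrm{ht}\rangle\le\frac{\mathrm{ht}(\sigma)}K.\tag{1}$$

### 5.3 The hub lemma

Each tester begins by listing the elements of the poset in uniformly random order. Let $\mathrm{rk}_\sigma(z)$ be the position of $z$ among the elements of $Z(\sigma)$ in this list. The *code length* of a child $e=(z,z')$ of $\sigma$ is
$$\mathrm{len}_\sigma(e)=\ln\big(4\,\mathrm{rk}_\sigma(z)^2\,\mathrm{rk}_\sigma(z')^2\big).$$
Since $\sum_i i^{-2}<2$, we have $\sum_e\exp(-\mathrm{len}_\sigma(e))\le1$.

A *witness tree* is a complete $K$-ary tree of states in which the children of each internal state form a split, and the leaves are genuine states of level $0$. Its *cost* is the sum of the code lengths along a root-to-leaf path, averaged over all such paths.

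**Lemma 5.2 (Hub lemma).** *Let $|P|<N$, $d\ge1$ and $\mathrm{ht}(P)\ge(1+1/k)K^d$. With probability at least $0.9$, there is a witness tree of height $d$ and cost at most $200k$.*

*Proof.* Let $u_1\prec\dots\prec u_m$ be a longest genuine chain, and let $u_0$ be the least element. Put
$$\ell_{-1}=0,\qquad\ell_0=1,\qquad\ell_h=K\ell_{h-1}+(K+1)\ell_{h-2}.$$
A *segment* of level $h$ is a range $[a,a+\ell_h]$ of positions in the chain. For $h\ge1$, divide it into $K+1$ *gaps* of length $\ell_{h-2}$, alternating with $K$ segments of level $h-1$. Consecutive ranges share an endpoint.

Start the root segment, of level $d$, at a uniformly random integer in $[0,k^3\ell_{d-1})$. Since $\ell_h\le(K+2)\ell_{h-1}$, it ends by position $K^de^{2d/K}(1+k^3/K)\le m$.

The *hub* of a gap $[a,b]$ is the first element of $Z(u_a,u_b)$ in the random list. The state of the root segment consists of its two end elements. The state of any other segment consists of the hubs of the two gaps adjacent to it in its parent. The hubs within a segment form a chain between the two elements of its state. A segment $[a,a+1]$ of level $0$ has state $(u_a,u_{a+1})$. Hence these states form a witness tree.

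Fix a root-to-leaf path by its sequence of child numbers. Let $\psi(a,r)=\ln|Z(u_a,u_{a+r})|$, with subscripts clipped to $[0,m]$. It lies in $[0,k]$. Let $\phi(r)$ be the expectation of $\psi(a,r)$ when $a$ is the starting position of the leaf.

A gap adjacent to a nonroot segment on the path starts at a fixed displacement of at most $2\ell_{d-1}$ from the leaf. Using the start of such a gap for $a$ therefore changes the expectation by at most $k\cdot2/k^3$.

Consider the step from a state $\sigma$ of level $h<d$ to its child, and let $z$ be either hub of that child. The set $Z(\sigma)$ lies inside $Z^+=Z(u_a,u_{a+\ell_{h+1}})$, where $a$ is the start of the gap to the left of the segment of $\sigma$. The hub $z$ is the first element of the subset $Z^-\subseteq Z^+$ given by a gap of length $\ell_{h-2}$. Neither $Z^+$ nor $Z^-$ depends on the random list. So the expected rank of $z$ in $Z^+$ is $(|Z^+|+1)/(|Z^-|+1)\le|Z^+|/|Z^-|$. By concavity of the logarithm,
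$$\mathbb E\ln\mathrm{rk}_\sigma(z)\le\phi(\ell_{h+1})-\phi(\ell_{h-2})+4/k^2 .$$

These bounds telescope to at most $3k+1$ over $1\le h<d$. At $h=d$ we use $\ln\mathrm{rk}_\sigma(z)\le k$. The expected sum of code lengths is therefore at most $d\ln4+4(4k+1)\le20k$. Average over the paths and apply Markov's inequality. ∎

### 5.4 The predictor

Fix a state $\sigma$ of positive level. Let $C_1\supseteq\dots\supseteq C_R$ be nonempty closed convex sets of flows, and let $w_1,\dots,w_R$ be positive functions on the children. Define
$$\pi_j(e)=e^{-\mathrm{len}_\sigma(e)}\prod_{i<j}w_i(e),\qquad x_j=\operatorname*{argmin}_{x\in C_j}\mathrm{KL}(x\|\pi_j).$$
The *prediction* $x_j$ does not depend on $w_j$. Its *gain* is
$$g_j=\max_{\text{flows }x}\big(\langle x,\ln w_j\rangle-\mathrm{KL}(x\|x_j)\big).$$
Taking $x=x_j$ for the lower bound, and using Jensen's inequality for the upper bound, we get
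$$\langle x_j,\ln w_j\rangle\le g_j\le\ln\langle x_j,w_j\rangle.\tag{2}$$

**Lemma 5.3.** *Every split $a\in C_R$ satisfies*
$$\sum_{j=1}^R g_j\ge\sum_{j=1}^R\langle a,\ln w_j\rangle-\langle a,\mathrm{len}_\sigma\rangle.$$

*Proof.* Put $C_{R+1}=C_R$ and $\Psi_j=\mathrm{KL}(x_j\|\pi_j)$. We have $\Psi_1\ge0$, because $\pi_1$ has total mass at most one. The Pythagorean inequality for entropic projections [Csi75] says that
$$\mathrm{KL}(x\|\pi_j)\ge\mathrm{KL}(x\|x_j)+\Psi_j\qquad\text{for all }x\in C_j.\tag{3}$$
Hence $\Psi_{j+1}=\mathrm{KL}(x_{j+1}\|\pi_j)-\langle x_{j+1},\ln w_j\rangle\ge\Psi_j-g_j$. It follows that
$$-\sum_jg_j\le\Psi_{R+1}\le\mathrm{KL}(a\|\pi_{R+1})\le\langle a,\mathrm{len}_\sigma\rangle-\sum_j\langle a,\ln w_j\rangle.\qquad∎$$

In our applications, $C_j$ is defined by at most $R$ additional linear constraints. The ellipsoid method finds a feasible flow whose objective is within $e^{-7k}$ of the optimum in time $N^{O(1)}$. By (3) and Pinsker's inequality, this flow is within $e^{-3k}$ of $x_j$ in $\ell_1$ distance. Using it in place of $x_j$, and storing numbers to $O(k)$ bits, changes each estimate below by $o(\eta)$. Our bounds leave room for this, so we describe the testers with exact predictions.

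### 5.5 The obstacle lemma

This subsection is used only for the improved tester. Define the *scales* $L_1=\lceil\ln k\rceil$ and $L_{i+1}=L_i^3$, stopping at the largest scale $L_s\le\sqrt k$. Then $s=\Omega(\ln\ln k)$.

Consider steps numbered $d,d-1,\dots,1$, taken in this order. A *block* of scale $L$ is a set of steps $(h-L,h]$, where $L\mid h$ and $0<h\le d$. Any two blocks are nested or disjoint. Each step has a finite set of integers, its *obstacles*, and some blocks are *open*.

A token moves through the steps at an integer height. At each step it drops by one if its height is an obstacle of that step and the step lies in no open block. Otherwise it keeps its height. This motion is monotone: a token that starts higher never ends lower.

**Lemma 5.4 (Obstacle lemma).** *Fix $c\ge1$ and $\gamma>0$. Suppose that $d\le D$ and that there are at most $k\ln\ln k$ obstacles in all. Suppose that blocks are open independently, each block of scale $L$ with probability at least $L^{-c}$. Then, from any starting height, the token drops by at most $\gamma D$ with probability $1-o(1)$.*

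*Proof.* Put $\mu_1=0$ and $\mu_{i+1}=L_i^2\mu_i+L_i^2$. Then $\mu_{i+1}/L_{i+1}=\mu_i/L_i+1/L_i$, so $\mu_i/L_i\le2/L_1$ for all $i$. For a block $\mathcal B$ of scale $L_i$, define
$$\Lambda(\mathcal B,y)=-\ln\Pr[\text{a token entering }\mathcal B\text{ at height }y\text{ drops by at most }\mu_i\text{ in }\mathcal B].$$
In this definition, blocks larger than $\mathcal B$ are regarded as closed. Opening them can only help. Since $\mathcal B$ itself may be open, $\Lambda(\mathcal B,y)\le c\ln L_i$.

Let $\Phi_i$ be the sum of $\Lambda(\mathcal B,y)$ over all blocks of scale $L_i$ and all integers $y$. A term vanishes unless $y$ is an obstacle somewhere in $\mathcal B$. Hence $\Phi_1=O(k(\ln\ln k)^2)$.

*Lanes.* Let $\mathcal B_1,\dots,\mathcal B_b$ be consecutive blocks of scale $L_i$, entered at height $y$, and let $r\ge1$. For $0\le q<r$, *lane* $q$ enters $\mathcal B_m$ at height $y_{q,m}=y-qL_i-(m-1)\mu_i$. Put
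$$\Lambda_q=\sum_{m=1}^b\Lambda(\mathcal B_m,y_{q,m}),\qquad\bar\Lambda(y)=\frac1r\sum_{q<r}\Lambda_q.$$

Start in lane $0$, and lower the token to its current lane before each block. Say that the lane *fails* if the token then drops by more than $\mu_i$ in the block. The drop is never more than $L_i$. So after a failure, the token can continue from the next block in the next lane.

The remaining blocks are independent of the past. Once lane $q$ is entered, it therefore fails with probability at most $1-e^{-\Lambda_q}$. Two applications of the AM–GM inequality give
$$\Pr[\text{total drop}>b\mu_i+rL_i]\le\prod_{q<r}(1-e^{-\Lambda_q})\le\big(1-e^{-\bar\Lambda(y)}\big)^r.\tag{4}$$

*Contraction.* Let $\mathcal B$ have scale $L_{i+1}$. Apply (4) to its $b=L_i^2$ subblocks, with $r=L_i$. We claim that
$$\Lambda(\mathcal B,y)\le(1-\beta)\bar\Lambda(y),\qquad\text{where }\beta=1/(12c).$$
Put $\xi=e^{\bar\Lambda(y)}$. If $\xi\ge r^{6c}$, then $\Lambda(\mathcal B,y)\le3c\ln r\le\bar\Lambda(y)/2$.

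Otherwise use the inequality $1-(1-t)^r\ge rt/(1+(r-1)t)$, valid for $t\in[0,1]$. With (4), it gives
$$e^{\Lambda(\mathcal B,y)}\le1+\frac{\xi-1}r\le\xi^{1-\beta}.$$
The last inequality holds at $\xi=1$. It also holds at $\xi=r^{6c}$, where its right side is $\xi/\sqrt r$. By concavity it holds in between, which proves the claim.

Since $\sum_y\bar\Lambda(y)=\sum_m\sum_y\Lambda(\mathcal B_m,y)$, we obtain $\Phi_{i+1}\le(1-\beta)\Phi_i$. As $s=\Omega(\ln\ln k)$, this gives $\Phi_s=o(k)$.

*Conclusion.* Fewer than $L_s$ steps precede the first block of scale $L_s$. Allow the token to drop at all of them, and let $y$ be the resulting height. Take $r=\lfloor\gamma D/(2L_s)\rfloor\ge k^{1/3}$ lanes through the blocks of scale $L_s$. We have
$$\sum_{0\le o<L_s}\bar\Lambda(y-o)\le\Phi_s/r.$$
So some offset $o$ has $\bar\Lambda(y-o)\le\Phi_s/(rL_s)=o(\ln k)$. Lower the token by this offset. The right side of (4) is then at most $\exp(-k^{1/3-o(1)})$. Outside this event, the total drop is at most $2L_s+2d/L_1+rL_s\le\gamma D$. ∎

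## 6. The basic tester

### 6.1 Description

If $m\ge N$, the tester rejects and sees nothing. If $m\le N^\kappa$, it sees everything and computes $\mathrm{ht}(P)$. Otherwise, let $d$ be the largest integer with $2K^d\le m$, so that $K^d>m/(2K)$.

Put $\tau=e^{-k}$. Let $\varphi(y)=y$ for $0\le y\le1$, and $\varphi(y)=1+\ln y$ for $y\ge1$. The table has an entry $X_j(\sigma)\in[\tau,1]$ for each round $1\le j\le R$ and each state $\sigma$ of level $h\le d$.

> **Entry** $X_j(\sigma)$
>
> 1. If $h=0$, return $1$ if $\sigma$ is genuine and $\tau$ otherwise. If $h\ge1$ and $\sigma$ has no split, return $\tau$.
> 2. Compute the prediction $x_j$, where every $C_i$ is the set of all flows and $w_i(e)=X_i(e)$.
> 3. Put $y_\omega=\sum_{e:\,\mathrm{node}(e)=\omega}x_j(e)X_j(e)$ and
> $$G(t)=\ln t-1+\sum_\omega\frac{\varphi(Ky_\omega/t)}K .$$
> Let $\hat G(t)$ be obtained by replacing the last sum with its sampled sum at level $h$. Only the sampled $y_\omega$ are evaluated.
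> 4. Minimize $\hat G(t)$ over $t\in\{1,e^{-\eta},e^{-2\eta},\dots,\tau\}$. Return the exponential of the minimum, clipped to $[\tau,1]$.
>
> **BasicTest** accepts if $X_j(\sigma)\ge\theta_0:=\exp(-200k/R-1)$ for some $j$ and some state $\sigma$ of level $d$.

### 6.2 Running time and inspections

There are $N^{O(1)}$ entries, and each takes time $N^{O(1)}$.

An entry uses a child in the same round only if the coin of the child's node is heads. All other uses decrease the round. Accordingly, say that $\omega$ *sees* $\omega'$ if there are dyadic intervals
$$\omega\supseteq\omega_{d-1}\supseteq\dots\supseteq\omega_0=\omega'$$
such that fewer than $R$ of the coins $(h,\omega_{h-1})$ are tails. This relation covers every inspection, and it can be computed by dynamic programming.

Let $|\omega|/|\omega'|=2^g$. The number of nested sequences is the coefficient of $z^g$ in $(1-z)^{-d}$. Evaluating at $z=2^{-\kappa}$ bounds it by $2^{\kappa g}(1-2^{-\kappa})^{-d}$. A given sequence has fewer than $R$ tails with probability at most $2^dk^{10d}K^{R-d}$. Since $k^{11d}\le N^{0.11\kappa}$,
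$$\Pr[\omega\text{ sees }\omega']\le2^{\kappa g}k^{11d}K^{R-d}\le2^{\kappa g}\cdot N^{0.11\kappa}\cdot2N^{\kappa/4}\cdot\frac{2K}m\le\frac{2^{\kappa g}N^\kappa}m.$$

### 6.3 Analysis of correctness

By (1), $Ky_\omega\le1$. So every term of the sum in $G(t)$ is at most $(k+1)/K$. With probability $1-o(1)$, the bound of Proposition 5.1 therefore holds for all states, rounds and values of $t$. Assume this from now on.

**Claim 6.1.** *Every state with a split satisfies*
$$g_j-1/k\le\ln X_j(\sigma)\le\ln\langle x_j,X_j\rangle+1/k.$$

*Proof.* For $s\in[0,1]$ we have $s\ln(y/s)+s\le\varphi(y)$, since the left side is largest at $s=\min(y,1)$. Let $x$ be a flow, and let $s_\omega$ be $K$ times its mass on children with node $\omega$. Then $s_\omega\le1$ by (1), and $\sum_\omega s_\omega=K$. The log-sum inequality gives, for every $t>0$,
$$\langle x,\ln X_j\rangle-\mathrm{KL}(x\|x_j)\le\ln t+\frac1K\sum_\omega s_\omega\ln\frac{Ky_\omega/t}{s_\omega}\le G(t).$$
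Thus $g_j\le G(t)$.

Proposition 5.1 gives $|\hat G(t)-G(t)|\le\eta(G(t)+k+2)$. Since $g_j\le0$ by (2), every $t$ in step 4 satisfies $\hat G(t)\ge g_j-\eta(k+2)$.

For the upper bound, take the least $t$ in step 4 with $t\ge\langle x_j,X_j\rangle$. Since $\varphi(y)\le y$, we have $G(t)\le\ln t\le0$. Hence $\hat G(t)\le\ln\langle x_j,X_j\rangle+\eta(k+3)$. Clipping preserves both bounds. ∎

*Proof of Theorem 4.1.* By (1), Claim 6.1 and induction on $h$,
$$X_j(\sigma)\le e^{h/k}\big(\mathrm{ht}(\sigma)/K^h+\tau\big).$$
Acceptance therefore implies $\mathrm{ht}(P)\ge K^d(\theta_0/e-\tau)$. We have $\theta_0=K^{-O(1/\kappa)}$ and $K^d>m/(2K)$. So this lower bound is at least $m/(\ln N)^c$ for a suitable $c=c(\kappa)$.

Conversely, suppose $\mathrm{ht}(P)\ge m$. With probability at least $0.9$, Lemma 5.2 gives a witness tree of cost at most $200k$. At an internal state $\sigma$ of this tree, with split $a$, Lemma 5.3 and Claim 6.1 give
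$$\sum_j\ln X_j(\sigma)\ge\Big\langle a,\sum_j\ln X_j\Big\rangle-\langle a,\mathrm{len}_\sigma\rangle-\frac Rk.$$
The sum $\sum_j\ln X_j$ is zero at the leaves. At the root it is therefore at least $-200k-R$. Hence $X_j\ge\theta_0$ at the root for some $j$. ∎

## 7. The improved tester

### 7.1 Formal description

We need the following further parameters.

| Name | Symbol | Value |
|---|---|---|
| Learning rate | $\alpha$ | $\varepsilon\kappa/100$ |
| Code length allowance | $A$ | $\lceil200/\alpha\rceil$ |
| Inner size bound at scale $L$ | $N_L$ | $K^{(A+2)L}$ |
| Inner exponent | $\kappa'$ | $\kappa/(4(A+2))$ |
| Inner approximation factor | $\Gamma_L$ | $(\ln N_L)^{c(\kappa')}$ |

Here $c(\kappa')$ is the constant of Theorem 4.1.

The table has entries $U_j(\sigma)\in[0,1]$, which are multiples of $\eta$ and nondecreasing in $j$. We put $U_j=0$ for $j\le0$, and $\Delta_j=U_j-U_{j-1}$. An entry for a state $\sigma=(u,v)$ of level $h\ge1$ is built from two kinds of candidates.

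**Prediction candidates.** An *advice sequence* for round $j$ is a list $q_1,t_1,\dots,q_{j-1},t_{j-1},q_j$, where $q_i\in\{0,\eta,\dots,1\}$ and $t_i\in\{\eta,2\eta,\dots,1,\infty\}$. It defines
$$C_i=\{\text{flows }x:\ \langle x,U_{i'-1}\rangle\ge q_{i'}\text{ for all }i'\le i\},\qquad w_i(e)=1+\alpha\,\mathbf 1[\Delta_i(e)\ge t_i].$$
For every advice sequence with $C_j\ne\emptyset$, compute the prediction $x_j$. This uses only rounds before $j$. Group the terms of $\langle x_j,U_j\rangle$ by node and take their sampled sum at level $h$. This sum, minus $3\eta$, is a candidate.

**Shortcut candidates.** These are defined for each scale $L$ dividing $h$. Consider the states $e=(z,z')$ of level $h-L$ with $z,z'\in Z(\sigma)$. Give each the *base weight* $b(e)=U_{j-L}(e)$.

For $z\preceq z'$ in $Z(\sigma)$, let $F(z,z')$ be the largest total base weight of a sequence of such states $(z_1,z_1'),\dots,(z_r,z_r')$ with
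$$z\preceq z_1\prec z_1'\preceq z_2\prec\dots\prec z_r'\preceq z'.$$
The empty sequence is allowed. The number $F(u,v)/K^L$ is a candidate.

Call $e$ *near* $\sigma$ if it can be reached from $\sigma$ by $L$ child steps of total code length at most $AL\ln K$. Summing $\exp(-\text{total code length})$ over all sequences of $L$ steps gives at most one. So at most $K^{AL}$ states are near $\sigma$.

For each multiple $\theta$ of $\eta$ in $[0,K^L]$, define a labeled poset $P_\theta$. Its elements are the pairs $(e,s)$ in which $e=(z,z')$ is near $\sigma$, the number $s\in[0,K^L]$ is a multiple of $\eta$, and
$$s\le F(u,z)+b(e),\qquad s+F(z',v)\ge\theta.$$
The label of $(e,s)$ is $I(e)$. For $e_1=(z_1,z_1')$ and $e_2=(z_2,z_2')$, we put $(e_1,s_1)\prec(e_2,s_2)$ if
$$z_1'\preceq z_2\qquad\text{and}\qquad s_2\le s_1+F(z_1',z_2)+b(e_2).$$
This relation is transitive by the definition of $F$. It respects the labels, and $|P_\theta|<N_L$. By construction, the states in any nonempty chain of $P_\theta$ extend to a sequence between $u$ and $v$ of base weight at least $\theta$.

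Let $t\le1$ range over $\eta,2\eta,4\eta,\dots$, and let $m$ range over the powers of two in $[\eta K^L,K^L]$. Declare $(e,s)$ genuine if $U_j(e)\ge b(e)+t$. Run **BasicTest** on $P_\theta$ with parameters $N_L,\kappa',m$, using $k^2$ independent seeds. If a majority of the runs accept, then
$$(\theta+tm/\Gamma_L)/K^L$$
is a candidate. There is one independent list of seeds for each triple $(h,L,m)$, shared by all $\sigma,j,\theta$ and $t$.

> **Entry** $U_j(\sigma)$, for $1\le j\le R$
>
> 1. If $h=0$, return $1$ if $\sigma$ is genuine and $0$ otherwise.
> 2. Otherwise, take the maximum of $U_{j-1}(\sigma)$ and all candidates. Cap it at $1$, round it down to a multiple of $\eta$, and return it.
>
> **ImprovedTest** accepts if $U_R(\sigma)\ge1-\varepsilon$ for some state $\sigma$ of level $d$.

### 7.2 Running time and inspections

There are at most $(k^3+1)^{2R}\le e^k$ advice sequences. Since $L\le\sqrt k$, we have $N_L\le N$. The running time is therefore $N^{O(1)}$.

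Let the triple $(h,j,\omega)$ stand for all entries of level $h$, round at most $j$, and node $\omega$. Such a triple depends directly only on the following triples, where $\omega'\subseteq\omega$:

1. $(h-1,j-1,\omega')$;
2. $(h-1,j,\omega')$, if the coin $(h,\omega')$ is heads;
3. $(h-L,j-L,\omega')$, for a scale $L\mid h$;
4. $(h-L,j,\omega')$, if $\omega$ sees $\omega'$ under one of the seeds for $h$ and $L$.

Triples with $j\le0$ need no evaluation. Let $S$ be the set of labels $i$ for which some $(0,j,\{i\})$ with $j\ge1$ is reachable from some $(d,R,\omega)$. This set depends only on the coins and seeds, and it is computable in time $N^{O(1)}$.

Fix $i$. We claim that it is reached from $(h,j,\omega)$ with probability at most
$$K^{\,j-h+\kappa h/2}\,|\omega|^{\kappa'}.\tag{5}$$
This is clear for $h=0$. For the induction step, a dependency of type 2 is present with probability $k^{10}/K$. One of type 4 is present with probability at most
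$$\sum_m\frac{k^2}m\Big(\frac{N_L|\omega|}{|\omega'|}\Big)^{\kappa'}\le2k^5K^{-L+\kappa L/4}\Big(\frac{|\omega|}{|\omega'|}\Big)^{\kappa'}.$$
These events are independent of the lower levels. So each dependency, of any type, contributes at most $k^{10}K^{-\kappa/4}\le k^{-15}$ times (5). At most $2k$ nodes contain $i$, so there are at most $k^2$ relevant dependencies. This proves (5).

Summing over the nodes at level $d$ gives
$$\Pr[i\in S]\le\frac{2k\cdot2N^{\kappa/4}\cdot N^{\kappa/2}\cdot(2N)^{\kappa/8}}T\le\frac{N^\kappa}T.$$

### 7.3 The estimates are never too large

With probability $1-o(1)$, every sampled sum is within $2\eta$ of its mean, and every majority vote satisfies the guarantee of Theorem 4.1. Indeed, there are $N^{O(1)}$ such events, and each fails with probability $e^{-\Omega(k^2)}$. For the rest of §7, fix random bits with this property.

We show by induction on $h$ that $U_j(\sigma)\le\mathrm{ht}(\sigma)/K^h$. A prediction candidate is at most $\langle x_j,U_j\rangle$, so (1) applies. The candidate $F(u,v)/K^L$ satisfies the bound because the genuine chains of consecutive states can be concatenated.

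If a vote accepts, then $P_\theta$ has a genuine chain with at least $m/\Gamma_L$ elements. Extend its states to a sequence of base weight at least $\theta$. Use $U_j$ for the states of the chain and $U_{j-L}$ for the others. This gives $\mathrm{ht}(\sigma)\ge K^{h-L}(\theta+tm/\Gamma_L)$, as required.

In particular, the tester rejects when $\mathrm{ht}(P)<(1-\varepsilon)T$.

### 7.4 Progress along a witness tree

Suppose now that $\mathrm{ht}(P)\ge(1+\varepsilon)T$. By Lemma 5.2, except with probability $0.1$, there is a witness tree of height $d$ and cost at most $200k$. Fix such a tree.

**Claim 7.1.** *Let $\sigma$ be an internal state of the tree, with split $a$. There are sets $M(e)\subseteq[R]$, one for each child $e$ in the split, of average size at most $2\langle a,\mathrm{len}_\sigma\rangle/\alpha^2$, such that for all $j\le R$,*
$$U_j(\sigma)\ge\mathbb E_{e\sim a}\big[U_{j-1}(e)+(1-\alpha)\,\mathbf 1[j\notin M(e)]\,\Delta_j(e)\big]-10\eta.$$

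*Proof.* The inequality is trivial for $j\le0$. For $j\ge1$, choose the advice inductively. Let $q_j$ be $\langle a,U_{j-1}\rangle$ rounded down to a multiple of $\eta$, so that $a\in C_j$. Once $x_j$ is determined, let $t_j$ be the least $t\in\{\eta,\dots,1\}$ with
$$x_j\{\Delta_j\ge t\}<(1-\alpha)\,a\{\Delta_j\ge t\}.$$
Here $x\{\cdot\}$ denotes probability under $x$. If there is no such $t$, put $t_j=\infty$. Let $M(e)=\{j:\Delta_j(e)\ge t_j\}$.

Summing over the positive multiples $t$ of $\eta$ below $t_j$ gives
$$\langle x_j,\Delta_j\rangle\ge(1-\alpha)\,\eta\sum_{t<t_j}a\{\Delta_j\ge t\}\ge(1-\alpha)\,\mathbb E_{e\sim a}\big[\mathbf 1[j\notin M(e)]\,\Delta_j(e)\big].$$
Also $\langle x_j,U_{j-1}\rangle\ge\langle a,U_{j-1}\rangle-\eta$. Finally, $U_j(\sigma)\ge\langle x_j,U_j\rangle-6\eta$. These three bounds prove the inequality.

To bound the sizes, let $m_j=a\{\Delta_j\ge t_j\}$. By (2), $g_j\le\alpha(1-\alpha)m_j$. On the other hand, $\langle a,\ln w_j\rangle\ge(\alpha-\alpha^2/2)m_j$. Lemma 5.3 now gives $\sum_jm_j\le2\langle a,\mathrm{len}_\sigma\rangle/\alpha^2$. The left side is the average size of $M(e)$. ∎

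**Claim 7.2.** *There is a constant $c_1$ with the following property. Let $\sigma$ be a state of the tree whose level is a positive multiple of the scale $L$. Let $e$ be a uniformly random descendant $L$ levels below it in the tree. Then for all $j\le R$,*
$$U_j(\sigma)\ge\mathbb E_e\big[U_{j-L}(e)+L^{-c_1}\,\mathbf 1[e\text{ near }\sigma]\,\big(U_j(e)-U_{j-L}(e)\big)\big]-10\eta.$$

*Proof.* Assume $j\ge1$. Let $\theta$ be the total base weight of the $K^L$ descendants. Pair each descendant with the total base weight up to and including it. The near descendants then form a chain of $P_\theta$.

Let $H$ be the sum of $U_j(e)-b(e)$ over the near descendants. Let $m_t$ be the number of them for which this difference is at least $t$. Then $H\le2\sum_t tm_t$, where $t$ ranges over the $O(\ln k)$ thresholds. So some $t$ has $tm_t\ge H/O(\ln k)$.

If $m_t\ge2\eta K^L$, let $m$ be the largest power of two not exceeding $m_t$. The vote for $\theta,t,m$ accepts, giving a candidate of at least $(\theta+tm_t/(2\Gamma_L))/K^L$. If $m_t<2\eta K^L$, the candidate $F(u,v)/K^L\ge\theta/K^L$ is smaller than this value by at most $\eta$.

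Since $L\ge\ln k$, we have $\ln N_L=O(L^2)$. Hence $\Gamma_L\cdot O(\ln k)\le L^{c_1}$ for a constant $c_1$, and the claim follows. ∎

### 7.5 Bounding the total delay

We read the two claims as rules for a random process. Choose a uniformly random root-to-leaf path in the tree. Step $h$ goes from level $h$ to level $h-1$. Make the following independent choices.

- Each step is *slow* with probability $\alpha$.
- Each block of scale $L$ is *marked* with probability $1/L$. A marked block is *fast* with probability $L^{-c_1}$, and *slow* otherwise.

A walker follows the path with a counter $j$, starting at the root with $j=R$. At a state $\sigma$ of level $h\ge1$, it moves as follows.

1. If some marked block begins with step $h$, it takes the largest one, of scale $L$ say. It moves $L$ levels down to a state $e$. It keeps $j$ if the block is fast and $e$ is near $\sigma$. Otherwise it subtracts $L$ from $j$.
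2. If there is no such block, it moves one level down to a state $e$. It subtracts $1$ from $j$ if the step is slow or $j\in M(e)$. Otherwise it keeps $j$.

The choice of rule is independent of the rest of the path, and of whether the chosen step or block is slow. By Claims 7.1 and 7.2, each move therefore increases the expected value of $U_j(\sigma)$ by at most $10\eta$. All leaves are genuine, so
$$U_R(\text{root})\ge\Pr[\text{the final counter is at least }1]-10\eta d.\tag{6}$$

Call a block of scale $L$ *heavy* if the code lengths of its steps on the path sum to more than $AL\ln K$. If a block is not heavy, the state at its bottom is near the state at its top. Call a step *frozen* if it is slow, or lies in a slow or heavy block.

The maximal heavy blocks are disjoint, so they cover at most $200k/(A\ln K)\le\alpha D$ steps in expectation. The expected number of frozen steps is thus at most
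$$\alpha d+2d/L_1+\alpha D\le3\alpha D.$$
This number exceeds $\kappa D/10$ with probability at most $0.3\varepsilon$.

The sum of $|M(e)|$ along the path has expectation at most $400k/\alpha^2$. It exceeds $k\ln\ln k$ with probability $o(1)$.

Consider a second counter, also starting at $R$. It loses $1$ at every frozen step. At any other step, leading to $e$, it loses $1$ exactly when its value is in $M(e)$ and the step lies in no marked block. We check that it never exceeds the walker's counter after a move.

- Under rule 1, either the walker loses nothing, or all $L$ steps are frozen.
- Under rule 2, the step lies in no marked block. If it is frozen, the second counter loses $1$. Otherwise both counters follow the same monotone rule.

Now condition on the path, the slow steps and the slow blocks. This determines the frozen steps. Blocks are still marked independently, each with probability at least $L^{-c_1-1}$.

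Add to the second counter the number of frozen steps taken so far. The result moves exactly as the token of §5.5, with the marked blocks open. Frozen steps have no obstacles. The obstacles of any other step are a fixed translate of its set $M(e)$. When there are at most $k\ln\ln k$ obstacles, Lemma 5.4 shows that the token drops by at most $\kappa D/10$ with probability $1-o(1)$.

Altogether, the walker loses at most $\kappa D/5\le R-1$ with probability at least $1-0.3\varepsilon-o(1)$. By (6), $U_R(\text{root})\ge1-\varepsilon$, and the tester accepts. This completes the proof of Theorem 4.2. ∎

## 8. The LIS approximation algorithm

We now prove Theorem 1.1, with relative error $O(\varepsilon/\delta)$ and time $n^{O(\delta)}/\lambda$. Both hidden constants are absolute, so rescaling $\delta$ and then $\varepsilon$ gives the theorem.

Assume that $\varepsilon\le1/100$. Break ties in $f$ by index. Pad $f$ with small decreasing values so that $n$ is a power of two. Let $B$ be the power of two in $[n^\delta,2n^\delta)$, and put $r=\lceil1/\varepsilon\rceil$.

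### 8.1 Windows and standard boxes

We regard $f$ as the set of points $(i,f(i))$, and an increasing subsequence as a *chain* of points. A *box* $Q=X\times Y$ is the product of an index interval and a value interval. We write $\mathrm{lis}(Q)$ for the size of its longest chain. A sequence of boxes is *increasing* if each lies strictly to the right of and above the previous one.

For an index interval $X$, let $2^s$ be the least power of two that is at least $|X|$. The *window* $W(X)$ is the union of the one or two dyadic intervals of length $2^s$ that meet $X$. We have $|W(X)|<4|X|$, and $X'\subseteq X$ implies $W(X')\subseteq W(X)$. Each index lies in $O(\log n)$ windows. Define
$$\mathrm{cnt}(Q)=|\{i\in W(X):f(i)\in Y\}|,\qquad\mathrm{size}(Q)=|W(X)|\cdot\mathrm{cnt}(Q)\le n^2.$$
Both quantities are monotone under inclusion. For a chain, they refer to its bounding box.

An integer interval is *round* if it has the form $(a2^s,b2^s]$ with $0<b-a\le B$. Every interval $X$ contains a round interval that omits fewer than $2|X|/B$ integers at each end. Each integer in $[n]$ lies in $O(B^2\log n)$ round subintervals of $[n]$.

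Let $W$ be a window, and let $V\in[1,|W|]$ be a power of $1+\varepsilon$. For each such pair, draw a sample that contains each index of $W$ independently with probability $\rho=\min(1,B^2/V)$. By the Chernoff bound, the following holds for all samples with probability $1-o(1)$, and we assume it.

> **(∗)** A value interval containing $m$ values of $f$ on $W$ contains between $\rho m/2-B$ and $2\rho m+B$ sampled values.

Let $y_1<y_2<\cdots$ be the sampled values. A *$(W,V)$-box* is a box $X\times[y_{a+1},y_b]$ in which $X$ and $(a,b]$ are round and $W(X)=W$. We call it a *standard box* with *target* $V$. Each point of the plane lies in $B^{O(1)}$ standard boxes. A standard box $Q$ is *full* if $\mathrm{lis}(Q)\ge V$.

**Lemma 8.1.** *There is a constant $J=J(\varepsilon,\delta)$ with the following property. The bounding box of any chain of $m$ points contains an increasing sequence of at most $J$ full standard boxes whose targets sum to at least $(1-10\varepsilon)m$.*

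*Proof.* We divide the chain recursively into consecutive *pieces*. A piece with fewer than $r$ points is divided into single points, each of which is a full standard box with target $1$.

Any other piece is divided into $r$ nearly equal *parts*. Call the piece *regular* if every part has size at least $B^{-1/2}$ times the size of the piece. We recurse on the parts of irregular pieces.

Consider a regular piece with $m'$ points, bounding box $X\times Y$ and count $C$. Both factors in the definition of size are monotone. So each part has count at least $C/\sqrt B$, and spans at least $|X|/(4\sqrt B)$ indices. Hence some round interval $X'\subseteq X$ contains the indices of parts $2,\dots,r-1$.

Let $W=W(X')$. Let $V$ be the largest power of $1+\varepsilon$ not exceeding the number of points in parts $3,\dots,r-2$. Then $V\ge(1-9\varepsilon)m'$.

Suppose that $Y$ contains $s$ sampled values for the pair $(W,V)$. The windows of parts $2$ and $r-1$ lie inside $W$. So the value range of each of these two parts contains at least $C/\sqrt B$ values of $f$ on $W$. We claim that each range contains more than $2s/B$ sampled values.

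If $\rho=1$, this follows from $s\le C$. Otherwise $\rho C\ge\rho V=B^2$. Then (∗) gives $s\le3\rho C$, and each range contains at least $\rho C/(2\sqrt B)-B>6\rho C/B$ sampled values.

We can therefore round the interval of sample ranks in $Y$ inward without losing parts $3,\dots,r-2$. This gives a full $(W,V)$-box inside $X\times Y$.

It remains to bound the recursion. A random point of an irregular piece falls, with probability at least $1/(2r)$, in a part whose size is smaller by a factor $\sqrt B$. This can happen to a point at most $4/\delta$ times. So a random point of the chain lies in at most $8r/\delta$ irregular pieces in expectation.

Discard all pieces at depth greater than $8r^2/\delta$. By Markov's inequality, this loses at most $m/r$ points. A constant number of boxes remain. ∎

Now let $Q=X\times Y$ be a $(W,V)$-box with $V>B^2$. Divide $W$ into $B$ equal *columns*, which are dyadic intervals. If $Y$ contains $s$ sampled values, cut it at sampled values into at most $B$ *rows*, each containing at most $\lceil s/B\rceil$ of them. A *grid box* is the part of $Q$ in a range of columns and a range of rows. We write $G\prec G'$ if both ranges of $G$ strictly precede those of $G'$.

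**Lemma 8.2.** *If $Q$ is full, there are grid boxes $G_1\prec G_2\prec\cdots$ with the following properties. Each $G_i$ contains an increasing sequence of at most $rJ$ full standard boxes, each of size at most $\mathrm{size}(Q)/\sqrt B$. The targets of all these boxes sum to at least $(1-11\varepsilon)V$.*

*Proof.* Put $C=\mathrm{cnt}(Q)\ge V$, so that $\rho C\ge B^2$. By (∗), each row contains at most $4\rho C/B$ sampled values, and hence at most $10C/B$ values of $f$ on $W$. An interval inside a column has its window inside that column. So a chain of $Q$ that lies in one row or one column has size at most $10\,\mathrm{size}(Q)/B\le\mathrm{size}(Q)/\sqrt B$.

Divide a longest chain of $Q$ greedily into *runs*. A run consists of its first point and all later points that share a row or a column with that point. By monotonicity, each run is consecutive and lies in one row or one column. The first points of successive runs differ in both row and column.

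Delete every $r$-th run, choosing the residue class with the fewest points. The remaining groups of runs lie in grid boxes $G_1\prec G_2\prec\cdots$. Apply Lemma 8.1 to each remaining run. ∎

### 8.2 Description

We use Theorem 4.2 with $N=B^7$ and $\kappa=\delta$. Let $T$ be the power of $K$ in $[B^2,KB^2)$. Put $\ell^*=\lceil4/\delta\rceil$. For $0\le\ell\le\ell^*$, we define which standard boxes are *$\ell$-accepted*.

> **Certify**$_\ell(Q)$, for a $(W,V)$-box $Q$
>
> 1. If $V\le B^2$, the sample is all of $W$. Accept exactly when $Q$ is full.
> 2. Otherwise, if $\ell=0$, reject.
> 3. Otherwise, put $u=(1-13\varepsilon)V/T$. Form the poset of pairs $(G,i)$, where $G$ is a grid box and $1\le i\le2T$. Put $(G,i)\prec(G',i')$ if $G\prec G'$, or if $G=G'$ and $i<i'$.
> 4. Declare $(G,i)$ genuine if $G$ contains an increasing sequence of $(\ell-1)$-accepted boxes whose targets are each at least $\varepsilon iu/(rJ)$ and sum to at least $(1-\varepsilon)iu$.
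> 5. Let $\nu(G)$ be the node of the interval of column numbers of $G$. Give $(G,i)$ the label $2T(\min\nu(G)+\max\nu(G))+i$.
> 6. Return the majority answer of $\lceil\ln n\rceil^2$ independent runs of **ImprovedTest**. Use one list of seeds for each triple $(\ell,W,V)$, shared by all $(W,V)$-boxes.
>
> **EstimateLIS**
>
> Find the largest sum of targets in an increasing sequence of $\ell^*$-accepted boxes whose targets are each at least $\lambda n/J$. Return this sum multiplied by $(1-15\varepsilon)^{\ell^*}$.

The labels increase along the order, because the center of $\nu(G)$ lies within the column range of $G$. The labels and the number of elements are both less than $N$.

### 8.3 Running time analysis

Call a triple $(\ell,W,V)$ a *request*, and give it the *weight* $|W|/V\ge1$. To serve it, we read the sample for $(W,V)$ and run **Certify**$_\ell$ on all $(W,V)$-boxes. The initial requests have $\ell=\ell^*$ and $V\ge\lambda n/J$. Their total weight is $O(\log n/\lambda)$.

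Consider a request with $\ell\ge1$ and $V>B^2$. For each dyadic interval $\nu$ of column numbers, let $t_\nu$ be the least $iu$ such that the label for $\nu$ and $i$ belongs to one of the sets $S$ given by the seeds. Put $t_\nu=\infty$ if there is no such $i$. By Theorem 4.2,
$$\mathbb E[1/t_\nu]\le\lceil\ln n\rceil^2\sum_{i\le2T}\frac{N^\delta}{T\cdot iu}=O\Big(\frac{B^{7\delta}\log^3n}V\Big).$$

To answer every inspection, it suffices to issue the requests $(\ell-1,W',V')$ in which, for some $\nu$, the window $W'$ lies within the columns of $\nu$ and $V'\ge\varepsilon t_\nu/(rJ)$.

If the columns of $\nu$ contain $n_\nu$ indices, these requests have total weight $O(n_\nu\log n/t_\nu)$. Also $\sum_\nu n_\nu=O(|W|\log n)$. So the expected weight issued by a request is at most $B^{8\delta}$ times its own weight.

The seeds at different levels are independent, and $8\delta\ell^*\le40$. The expected weight of all requests is therefore $B^{O(1)}/\lambda$. The requests can be listed from the top down in time $B^{O(1)}$ per issued request, without reading $f$.

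The sample for a request has expected size at most $B^2|W|/V$. Hence the queries are nonadaptive. The expected numbers of queries and of boxes to be certified are both $B^{O(1)}/\lambda$.

We serve the requests in increasing order of $\ell$. Each accepted box is reported, using binary search in the samples, to the $B^{O(1)}$ requested standard boxes that contain it. An inspection asks for a heaviest increasing sequence among reported boxes. A sweep from left to right with a prefix-maximum structure finds it in time nearly linear in their number. Each box makes $B^{O(1)}$ inspections and uses $B^{O(1)}$ further time.

The expected running time is thus $B^{O(1)}/\lambda=n^{O(\delta)}/\lambda$. We stop the algorithm at ten times this bound, which adds at most $0.1$ to the failure probability.

### 8.4 Analysis of correctness

Condition on the samples and on the seeds below level $\ell$. This fixes all the posets at level $\ell$, including their genuine elements. There are $n^{O(1)}$ standard boxes. So with probability $1-o(1)$, every majority vote at every level satisfies the guarantee of Theorem 4.2. Assume this.

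**Claim 8.3.** *Let $Q$ be a standard box with target $V$.*

1. *If $Q$ is $\ell$-accepted, then $\mathrm{lis}(Q)\ge(1-15\varepsilon)^\ell V$.*
2. *If $Q$ is full and $\mathrm{size}(Q)\le B^{\ell/2}$, then $Q$ is $\ell$-accepted.*

*Proof.* Both statements are clear when $V\le B^2$. They also hold when $\ell=0$, since a full box of size one has $V=1$. For the remaining case, use induction on $\ell$.

If $Q$ is accepted, its poset has a genuine chain with at least $(1-\varepsilon)T$ elements. For each grid box $G$ in this chain, let $i_G$ be the largest $i$ that occurs with it. Then $\sum_Gi_G\ge(1-\varepsilon)T$. By induction,
$$\mathrm{lis}(G)\ge(1-15\varepsilon)^{\ell-1}(1-\varepsilon)\,i_Gu.$$
Summing over $G$ proves the first statement, since $(1-\varepsilon)^2(1-13\varepsilon)\ge1-15\varepsilon$.

For the second statement, apply Lemma 8.2. By induction, all the standard boxes it provides are $(\ell-1)$-accepted. Let $v_G$ be the sum of their targets in the grid box $G$.

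Suppose $iu\le v_G$ and $i\le2T$. Discarding the targets below $\varepsilon iu/(rJ)$ loses at most $\varepsilon iu$, so $(G,i)$ is genuine. The sequence has at most $B\le\varepsilon T$ grid boxes. The poset therefore has a genuine chain of size at least
$$\min\Big(2T,\ \frac{(1-11\varepsilon)V}u-B\Big)\ge(1+\varepsilon)T.$$
Hence $Q$ is accepted. ∎

*Proof of Theorem 1.1.* The first part of Claim 8.3 gives $\mathrm{est}\le\mathrm{lis}_f$.

For the lower bound, apply Lemma 8.1 to a longest chain. Every box has size at most $n^2\le B^{\ell^*/2}$, so all the resulting boxes are $\ell^*$-accepted. Discarding those with target below $\lambda n/J$ loses at most $\lambda n$. Therefore
$$\mathrm{est}\ge(1-15\varepsilon)^{\ell^*}\big((1-10\varepsilon)\,\mathrm{lis}_f-\lambda n\big)\ge\big(1-O(\varepsilon/\delta)\big)\,\mathrm{lis}_f-\lambda n.$$
The running time was bounded in §8.3, and the total failure probability is $0.1+o(1)$. ∎
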